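\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}

\title{Optimal Bounds on Near Neighbor Search from Metric Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Panigrahy, Talwar and Wieder derived cell probe lower bounds for near neighbor search from the robust expansion of the underlying graph. Their bounds decay exponentially with the number of probes $t$, and they conjectured that the decay can be removed. We determine the correct dependence on $t$.

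We show that a randomized $t$-probe data structure for $n$ points needs $\Omega(n\Psi^{1/t})$ bits, where $\Psi$ is the robust expansion with the size restriction placed on the data side instead of the query side. For $c$-approximate near neighbor search in Hamming space this gives space $n^{1+\frac{2c-1}{(c-1)^2t}-o(1)}$, which improves on the known bounds for every constant $t\ge2$ at logarithmic word size. For every constant $t$ we construct graphs on which the general bound is tight up to polylogarithmic factors.

We also disprove both the static and the dynamic conjecture. In particular, there are graphs of almost maximal robust expansion on which neighbor search has a deterministic solution with space $n^{1+\alpha}$ and polylogarithmic query time, for any constant $\alpha>0$.
\end{abstract}

\section{Introduction}

A near neighbor data structure stores $n$ points of a metric space, and must decide whether a query point is close to one of them after reading only a few memory cells. The basic question is how the tradeoff between space and the number of reads depends on the geometry.

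Panigrahy, Talwar and Wieder~\cite{PTW10} gave a general answer in terms of a graph parameter $\Phi_r$, the robust expansion. Their main theorem says that a randomized data structure making $t$ probes into $m$ cells of $w$ bits satisfies
\begin{equation}\label{eq:ptw}
\Big(\frac{mwt^4}{n}\Big)^{2t}\ge\Phi_r\Big(\frac1m,\frac\gamma t\Big)
\qquad\text{and}\qquad
\frac{m^tw}{n}\ge\Phi_r\Big(\frac1{m^t},\frac\gamma t\Big)
\end{equation}
for a constant $\gamma$. The two inequalities come from different sampling arguments, and each has a weakness. The first ignores the expansion of sets of measure below $1/m$ whenever that is larger. The second is typically vacuous once $t$ is a large constant. It was conjectured in~\cite{PTW10} that the truth is much stronger, and that $t$ should enter as a factor and not as an exponent.

In this work we replace \eqref{eq:ptw} by a single stronger inequality, show that its exponent is optimal, and give counterexamples to the conjecture and to its dynamic version.

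\subsection{Basic Definitions}

We use the weighted setting of~\cite[Section 3]{PTW10}. Let $G=(U,V,E)$ be a finite bipartite graph. In \emph{Graphical Neighbor Search} (GNS) the database consists of points $x_1,\dots,x_n\in U$ carrying bits $b_1,\dots,b_n$. If a query $y\in V$ is adjacent to $x_i$ for exactly one $i$, the answer must be $b_i$. Other queries may be answered arbitrarily.

Let $e$ be a distribution on $E$, with marginals $\mu$ on $U$ and $\nu$ on $V$, both of full support. Let $\nu_x$ be the distribution of the other endpoint of an edge given its endpoint $x\in U$. In the \emph{random instance} the points $x_i\sim\mu$, the uniform bits $b_i$ and a uniform index $i^*\in[n]$ are independent, and the query is $y\sim\nu_{x_{i^*}}$. A data structure has \emph{advantage} $\eps$ if it outputs $b_{i^*}$ with probability at least $\frac12+\eps$.

The instance is \emph{$\zeta$-weakly independent} if independent samples from $\mu$ and $\nu$ are adjacent with probability at most $\zeta/n$. In that case, solving GNS with probability $\frac12+\eps+\zeta$ gives advantage $\eps$.

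\begin{definition}[Robust expansion]
A set $B\subseteq U$ \emph{$\gamma$-captures} a nonempty set $A\subseteq V$ if $e(B,A)\ge\gamma\nu(A)$. With $\min\emptyset=\infty$, let
\begin{align*}
\Phi_r(\delta,\gamma)&=\min\{\mu(B)/\nu(A): B\text{ $\gamma$-captures }A,\ \nu(A)\le\delta\},\\
\Psi(\beta,\gamma)&=\min\{\mu(B)/\nu(A): B\text{ $\gamma$-captures }A,\ \mu(B)\le\beta\}.
\end{align*}
\end{definition}

The first quantity is that of~\cite{PTW10}. The second restricts the data side instead. Both are nonincreasing in their first argument.

\subsection{Our Contributions}

Throughout, a $t$-probe data structure has $t$ tables of $m$ cells, and a cell holds $w$ bits.

\subsubsection{Bounds for Randomized Algorithms}

\begin{theorem}\label{thm:main}
For every $(G,e)$ and every $0<\eps\le\frac12$, a randomized adaptive $t$-probe data structure with advantage $\eps$ satisfies
\[
\Big(\frac{256\,tmw}{\eps^2n}\Big)^{t}\ \ge\ \frac{\eps^3}{16}\,\Psi\Big(\frac{256\,t^2w}{\eps^4n},\frac{\eps}{16t}\Big).
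\]
\end{theorem}

In terms of $\Phi_r$, the theorem gives one inequality for each scale $\delta$.

\begin{corollary}\label{cor:phi}
Under the same hypotheses, if $\delta\ge2\max_y\nu(y)$ then
\[
\Phi_r\Big(\delta,\frac{\eps}{16t}\Big)\le\max\Big\{\frac{16}{\eps^3}\Big(\frac{256\,tmw}{\eps^2n}\Big)^t,\ \frac{512\,t^2w}{\eps^4n\delta}\Big\}.
\]
\end{corollary}

Let $\eps$ be constant. The choice $\delta=1/m$ gives the first inequality of~\eqref{eq:ptw} with $(O(mwt/n))^t$ in place of $(mwt^4/n)^{2t}$. The choice $\delta=m^{-t}$ gives the second, up to a factor $O(t^2)$. The two terms balance near $\delta=(w/n)(n/tmw)^t$, and this scale gives new bounds for the standard metrics.

\begin{corollary}\label{cor:hamming}
Let $1<c=O(1)$, $d=\omega(\log n/(c-1)^2)$ and $tw\le n^{o(1)}$. A $t$-probe data structure for the decision version of $c$-approximate near neighbor search in $\{0,1\}^d$, with success probability $2/3$, satisfies
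\[
tmw=\Omega\Big(n^{1+(1-o(1))\frac{2c-1}{(c-1)^2\,t}}\Big).
\]
\end{corollary}

For example, with $c=2$ and three probes the space bound rises from $n^{4/3-o(1)}$ to $n^{2-o(1)}$. Here $c$ may depend on $n$. Take $c=1+\alpha$ with $\alpha\ge1/\polylog n$, space $n\polylog n$ and $w\le\polylog n$. Then
\[
t=\Omega\Big(\frac{\log n}{\alpha^2\log\log n}\Big),
\]
whereas~\cite{AIP06,PTW10} give the sum $\Omega(\alpha^{-2}+\log n/\log\log n)$.

\subsubsection{An Upper Bound}

The exponent $t$ in Theorem~\ref{thm:main} cannot be lowered. All graphs that we construct are biregular, with $e$ uniform on the edges.

\begin{theorem}\label{thm:tight}
Fix $\rho>0$ and $0<\alpha\le\frac12$. For all large $n$, all $t\le\log n$ and all $\gamma\in[\log^{-2}n,\frac12]$ there are a word size $w\le(\log n)^{O(\log^2(t/\gamma))}$ and an $o(1)$-weakly independent graph such that
\[
\Psi\Big(\frac{w\log^3n}{n},\gamma\Big)\ge n^\rho,
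\]
and GNS on this graph has a deterministic nonadaptive $t$-probe data structure, correct on all inputs, with
$tmw\le w^{12}\,n^{1+\rho/\lceil(1-\alpha)t\rceil}$.
\end{theorem}

Take $\gamma=\eps/16t$ with $\eps$ constant. By Theorem~\ref{thm:main}, every $t$-probe data structure for this graph with word size $w$ and advantage $\eps$ uses $\Omega(n^{1+\rho/t})$ bits. If $t$ is constant we may take $\alpha<1/t$, and the two bounds agree up to a polylogarithmic factor. For all $t=o(\log n/(\log\log n)^3)$ they determine $\log(tmw/n)$ up to a factor arbitrarily close to $1$.

\subsubsection{The Static Conjecture}

Conjecture 1.6 of~\cite{PTW10} asserts that $mwt/n\ge\Phi_r(\frac1m,\frac1{2t})^{\Omega(1)}$ on every weakly independent instance. It is false.

\begin{theorem}\label{thm:static}
For all large $n$ and all integers $2\le k\le\log n/\log\log n$ there is a $\frac1n$-weakly independent graph with $\Phi_r(\frac1n,\gamma)\ge\gamma^2n/2$ for every $\gamma>0$, on which GNS has a deterministic data structure, correct on all inputs, with
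\[
w=O(\log n),\qquad t=O(n^{1/k}\log^4n),\qquad n\le m\le n^{1+2/k}k^{O(k)}\log n.
\]
\end{theorem}

With $k=\lceil\sqrt{\log n/\log\log n}\,\rceil$ we get $mwt/n=n^{o(1)}$, while $\Phi_r(\frac1m,\frac1{2t})\ge n^{1-o(1)}$. The conjecture stays false if $\frac1{2t}$ is replaced by $n^{-1/3}$. With $k=\lfloor\alpha\log n/\log\log n\rfloor$ for a small constant $\alpha$, the space is $n^{1+O(\alpha)}$ and the query time is polylogarithmic.

\subsubsection{Dynamic Data Structures}

Now let points be inserted and deleted, with at most $n$ present at a time, and let $t_U$ be the update time. Conjecture 1.7 of~\cite{PTW10} is the weaker assertion that $t_Ut\ge\Phi_r(\frac1{nt_U},\frac1{2t})^{\Omega(1)}$. It fails as well.

\begin{theorem}\label{thm:dynamic}
There are $o(1)$-weakly independent graphs with dynamic GNS data structures satisfying $t,t_U\le n^{o(1)}$, of each of the following kinds.
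\begin{enumerate}
\item[(a)] The structure is deterministic, $w=O(\log n)$, $t_U$ is amortized, and $\Phi_r(\frac1n,\frac1{2t})\ge n^{1-o(1)}$.
\item[(b)] The structure errs with probability $o(1)$ on each query, $w\le n^{o(1)}$, $t_U$ is a worst-case bound, and $\Phi_r(\frac1n,\frac1{2t})\ge n^{1/2-o(1)}$.
\end{enumerate}
\end{theorem}

Our upper bounds concern general graphs, as do the conjectures. We do not know whether the conjectures hold for the Hamming cube itself, or whether Corollary~\ref{cor:hamming} is tight for any $t\ge2$.

\subsection{Related Work}

For algorithms that are both randomized and approximate, Andoni, Indyk and P\u{a}tra\c{s}cu~\cite{AIP06} proved a space bound of $n^{\Omega(1/(\alpha^2t))}$ at approximation $1+\alpha$. The bound $n^{1+\Omega(1/(ct))}$ is due to~\cite{PTW08,PTW10}. The expansion framework was later applied to $\ell_\infty$ and earth mover distance~\cite{KP12} and to Bregman divergences~\cite{AV15}. Higher bounds are known if randomization or approximation is disallowed~\cite{PT06}, and for zero-error algorithms~\cite{Yin16}.

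Andoni, Laarhoven, Razenshteyn and Waingarten~\cite{ALRW17} computed the robust expansion of the cube and deduced the tight one-probe bound $n^{(c/(c-1))^2-o(1)}$. This is the case $t=1$ of Corollary~\ref{cor:hamming}. To our knowledge, their computation combined with~\eqref{eq:ptw} was the best bound for $t\ge3$, and for $t=2$ with $w=\Omega(\log n)$.

\paragraph{Comparison to~\cite{PTW10}:} We keep their plan, which is to sample cells, use expansion to show that neighborhoods are shattered, and decode the bits from the sample. The new ingredient in the lower bound is the choice of sampling probabilities. Their matching upper bound is for one probe, while Theorem~\ref{thm:tight} treats $t$ probes.

\paragraph{Restricted Models:} For two probes and $w=o(\log n)$, the one-probe bound persists~\cite{ALRW17}, and in that case it is stronger than Corollary~\ref{cor:hamming}. For other explicit problems with short words, the dependence on $t$ has been improved quadratically~\cite{KPI25,GLY25}. Theorem~\ref{thm:tight} rules out such an improvement of Theorem~\ref{thm:main} at polylogarithmic word size. Polynomial lower bounds hold for list-of-points structures~\cite{ALRW17} and for dynamic structures of low contention~\cite{PTW10}. Our dynamic structures contain small tables that every query reads, so their contention is high.

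\subsection{Notation and Preliminaries}

The $k$th probe of a query $y$ goes to table $T_k$. Its address is a fixed function of $y$ and the $k-1$ words already read, and the output is a fixed function of $y$ and all $t$ words. A structure with a single memory fits this model by repeating the memory $t$ times. Computation is free, and a randomized structure is a distribution over deterministic ones.

For $g:V\to\mathbb R$ we write $\nu(g)=\sum_y\nu(y)g(y)$, and likewise $\nu_x(g)$. We put $e(B,g)=\sum_{x\in B}\mu(x)\nu_x(g)$. Mutual information $\I$ is measured in nats, and $\log$ is to base $2$.

\subsection{Overview of Techniques}

\noindent{\em Weighted Sampling:} We can afford to reveal about $s\approx n/tw$ cells of each table. We reveal a cell with probability $s/m$, plus $s$ times the weight of the surviving queries that read it. The two terms play the roles of cell sampling and path sampling in~\cite{PTW10}. Survivors are reweighted by the inverse probability, as in the Horvitz--Thompson estimator~\cite{HT52}. (An estimator of this type is used for adaptive relaxed local decoding in~\cite{GGS26}.)

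A cell harms the estimate for a data point $x$ if it holds too much of the neighborhood of $x$. Let $B$ be the set of points that a given cell harms. The second term of the probability makes $\mu(B)$ at most about $1/s$. The first term keeps all weights below $(m/s)^t$. So if such sets $B$ carried many edges, $\Psi$ would be at most about $(m/s)^t$.

\medskip\noindent{\em Algebraic Data Structures:} Theorems~\ref{thm:tight} and~\ref{thm:static} both use incidences between points and Parvaresh--Vardy curves~\cite{PV05,GUV09}. In the first, a query is a family of curves. It is split into $t$ short shares, which serve as addresses, and the cells hold derivatives, as in protocols for simultaneous messages and private information retrieval~\cite{BGKL03,WY05}. In the second, the data are curves and the query is a point. The neighborhood of a data point is then large and well spread, but vanishing on it imposes few conditions on a polynomial. This reduces GNS to polynomial evaluation, which has efficient data structures~\cite{KU11,BGKM22}.

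\section{Randomized Lower Bounds}

\subsection{Preliminaries}

We need expansion in a form that applies to weighted sets of queries.

\begin{lemma}\label{lem:mixing}
Let $0<K\le\Psi(\beta,\gamma)$, $\mu(B)\le\beta$ and $g:V\to[0,\Lambda]$. Then $e(B,g)\le\gamma\nu(g)+\Lambda\mu(B)/K$.
\end{lemma}
\begin{proof}
Let $A=\{y:e(B,y)>\gamma\nu(y)\}$. Either $A$ is empty or $B$ $\gamma$-captures it, so $\nu(A)\le\mu(B)/K$. The queries in $A$ contribute at most $\Lambda\nu(A)$ to $e(B,g)$, and the others at most $\gamma\nu(g)$.
\end{proof}

\begin{lemma}\label{lem:info}
Let $X,Y$ be finite random variables, and let $X'$ be a copy of $X$ independent of $Y$.
\begin{enumerate}
\item[(a)] If $|\phi|\le1$ then $\Ex\phi(X,Y)\le\Ex\phi(X',Y)+\sqrt{2\I(X;Y)}$.
\item[(b)] If $0\le\phi\le1$ then $\Ex\phi(X,Y)\le2\Ex\phi(X',Y)+\I(X;Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Pinsker's inequality. For (b), the Donsker--Varadhan inequality gives $\Ex\phi(X,Y)\le\I(X;Y)+\ln\Ex\exp(\phi(X',Y))$, and $\exp(\phi)\le1+2\phi$.
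\end{proof}

For the proof of Theorem~\ref{thm:main} we fix the coins of the data structure so that its advantage is still at least $\eps$. Set
\[
s=\frac{\eps^2n}{64tw},\qquad \eta=\frac{\eps^2}{4t},\qquad \gamma=\frac{\eps}{16t},\qquad \beta=\frac1{\eta s}=\frac{256t^2w}{\eps^4n},\qquad R=\max\Big\{1,\frac ms\Big\},
\]
and let $K$ be any finite number with $0<K\le\Psi(\beta,\gamma)$.

\subsection{Expansion to Shattering}

\begin{definition}[Heavy functions]
For $g:V\to[0,\infty)$ let $\pi(g)=\min\{1,\ s/m+s\nu(g)\}$. We call $g$ \emph{heavy for} $x\in U$ if $\pi(g)<1$ and $\nu_x(g)>\eta\pi(g)$.
\end{definition}

Note that $\pi(g)\ge1/R$.

\begin{lemma}\label{lem:shatter}
Let $g:V\to[0,\Lambda]$, and let $B$ be the set of points for which $g$ is heavy. Then
$e(B,g)\le\big(\gamma+\frac{\Lambda R}{\eta K}\big)\nu(g)$.
\end{lemma}
\begin{proof}
We may assume $\pi(g)<1$, so that $\pi(g)\ge s\nu(g)$. Since $\Ex_{x\sim\mu}\nu_x(g)=\nu(g)$, Markov's inequality gives
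\[
\mu(B)\le\frac{\nu(g)}{\eta\pi(g)}\le\min\Big\{\beta,\frac{R\nu(g)}{\eta}\Big\}.
\]
The first bound lets us apply Lemma~\ref{lem:mixing}, and the second then gives the claim.
\end{proof}

\subsection{Weighted Sampling}

\noindent{\em Sampling Procedure:} Draw a random database $D$ and build its tables. We define weights $f_0,\dots,f_t$ on $V$ and transcripts $Z_0,\dots,Z_t$, starting with $f_0\equiv1$ and $Z_0$ empty. In round $k$, for each address $a\in[m]$ let
\[
g_{k,a}(y)=f_{k-1}(y)\cdot\one[\text{the $k$th probe of $y$ has address $a$}],\qquad \pi_{k,a}=\pi(g_{k,a}).
\]
Toss fresh independent coins $\xi_{k,a}\in\{0,1\}$ with means $\pi_{k,a}$. Obtain $Z_k$ from $Z_{k-1}$ by appending these coins and the words $T_k[a]$ with $\xi_{k,a}=1$. Put
\[
f_k=\sum_a\frac{\xi_{k,a}}{\pi_{k,a}}\,g_{k,a}.
\]
Write $Z=Z_t$. The following facts hold by induction on $k$.
\begin{enumerate}
\item[(i)] If $f_k(y)>0$, then $Z_k$ contains the first $k$ words that $y$ reads. The functions $f_k$ and $g_{k+1,a}$ are determined by $Z_k$.
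\item[(ii)] $0\le f_k\le R^k$.
\item[(iii)] $\Ex[f_k(y)\mid D]=1$ for every $y$.
\end{enumerate}
Let $(x,b)=(x_{i^*},b_{i^*})$, where $i^*$ is uniform and independent of $(D,Z)$.

\begin{lemma}\label{lem:little}
$\I(x,b;Z)\le\eps^2/32$.
\end{lemma}
\begin{proof}
By (i), given $Z_{k-1}$ the coins of round $k$ are independent of $D$. By (iii), the expected number of words revealed in round $k$ is at most $s+s\Ex\nu(f_{k-1})=2s$. The chain rule gives $\I(D;Z)\le2stw=\eps^2n/32$. The pairs $(x_i,b_i)$ are independent and identically distributed, so
\[
\I(x,b;Z)\le\I(x,b;Z\mid i^*)=\frac1n\sum_i\I(x_i,b_i;Z)\le\frac1n\I(D;Z).\qedhere
\]
\end{proof}

\noindent{\em The Decoder:} From here to the end of this section bits are $\pm1$. Let $\out(y)$ be the output on query $y$ and database $D$, and define
\[
M_k=b\cdot\nu_x(f_k\cdot\out).
\]
Then $|M_0|\le1$ and $\Ex M_0\ge2\eps$. Let $\clip$ denote truncation to $[-1,1]$. By (i), $\nu_x(f_t\cdot\out)$ is a function of $(x,Z)$, so $\clip(M_t)$ is $b$ times a function of $(x,Z)$. Since $b$ and $x$ are independent, $\I(b;x,Z)\le\I(x,b;Z)$. Lemmas~\ref{lem:info}(a) and~\ref{lem:little} therefore give
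\begin{equation}\label{eq:decoder}
\Ex\,\clip(M_t)\le\eps/4.
\end{equation}
We next show that $M_t$ is close to $M_0$ when the expansion is large.

\begin{lemma}\label{lem:close}
$\displaystyle\Ex\min\{2,|M_t-M_0|\}\le\eps+\frac{\eps^2}{8}+\frac{32t^2R^t}{\eps^2K}$.
\end{lemma}
\begin{proof}
We have $M_t-M_0=\sum_{k,a}X_{k,a}$, where
\[
X_{k,a}=\Big(\frac{\xi_{k,a}}{\pi_{k,a}}-1\Big)\,b\,\nu_x(g_{k,a}\cdot\out).
\]
Given $\mathcal F_{k-1}=(D,i^*,Z_{k-1})$, the terms of round $k$ are independent and have mean zero. Call $(k,a)$ heavy if $g_{k,a}$ is heavy for $x$, and light otherwise. This is determined by $\mathcal F_{k-1}$. Split the sum accordingly as $X_{\rm light}+X_{\rm heavy}$.

\medskip\noindent{\em Light terms.} For a light pair,
\[
\Ex[X_{k,a}^2\mid\mathcal F_{k-1}]\le(1/\pi_{k,a}-1)\,\nu_x(g_{k,a})^2\le\eta\,\nu_x(g_{k,a}).
\]
The terms are orthogonal, so by (iii), $\Ex X_{\rm light}^2\le\eta\sum_k\Ex\nu_x(f_{k-1})=\eta t$. Hence $\Ex|X_{\rm light}|\le\eps/2$.

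\medskip\noindent{\em Heavy terms.} Let $H_k$ be the sum of $\nu_x(g_{k,a})$ over the heavy pairs of round $k$, and let $Y_k$ be the sum of $|X_{k,a}|$ over the same pairs. Put $H=\sum_kH_k$. Then $H_1,\dots,H_k$ are determined by $\mathcal F_{k-1}$, and $\Ex[Y_k\mid\mathcal F_{k-1}]\le2H_k$. Moreover,
\[
\min\{2,|X_{\rm heavy}|\}\le2\cdot\one[H>1]+\sum_kY_k\,\one[H_1+\dots+H_k\le1].
\]
Since $\sum_kH_k\one[H_1+\dots+H_k\le1]\le\min\{1,H\}$, taking expectations gives
\[
\Ex\min\{2,|X_{\rm heavy}|\}\le4\,\Ex\min\{1,H\}.
\]
By (i), $H=H(x,Z)$ is a function of $x$ and $Z$ alone. Let $x'\sim\mu$ be independent of $Z$. Lemma~\ref{lem:shatter}, applied to each $g_{k,a}$ with $\Lambda=R^{t-1}$, together with (iii) gives
\[
\Ex H(x',Z)\le t\Big(\gamma+\frac{R^t}{\eta K}\Big)=\frac\eps{16}+\frac{4t^2R^t}{\eps^2K}.
\]
By Lemmas~\ref{lem:info}(b) and~\ref{lem:little}, $\Ex\min\{1,H(x,Z)\}\le2\Ex H(x',Z)+\eps^2/32$. Thus
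\[
\Ex\min\{2,|X_{\rm heavy}|\}\le\frac\eps2+\frac{\eps^2}8+\frac{32t^2R^t}{\eps^2K}.
\]
Adding the bound for the light terms finishes the proof.
\end{proof}

\subsection{Main Result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $m\le s$, every cell is revealed and $M_t=M_0$, which contradicts~\eqref{eq:decoder}. So $R=m/s>1$. As $|M_0-\clip(M_t)|\le\min\{2,|M_t-M_0|\}$, inequality~\eqref{eq:decoder} and Lemma~\ref{lem:close} give
\[
2\eps\le\Ex M_0\le\frac\eps4+\eps+\frac{\eps^2}8+\frac{32t^2R^t}{\eps^2K}.
\]
The last term is therefore at least $\eps/2$. Using $4t^2\le4^t$, we get $K\le64t^2R^t/\eps^3\le16(4R)^t/\eps^3$. Finally, $4R=256tmw/(\eps^2n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phi}]
It suffices to show that $\Phi_r(\delta,\gamma)\le\max\{\Psi(\beta,\gamma),2\beta/\delta\}$. Let $A,B$ attain $\Psi(\beta,\gamma)$. If $\nu(A)\le\delta$ we are done. Otherwise order $A$ by decreasing $e(B,y)/\nu(y)$. Then $B$ $\gamma$-captures every nonempty prefix, and some prefix has measure in $(\delta/2,\delta]$.
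\end{proof}

\section{Applications}

In this section we prove Corollary~\ref{cor:hamming}. Table~\ref{tab} compares it with the bound obtained from~\eqref{eq:ptw} and the expansion estimate of~\cite{ALRW17}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c|c|c}
 & general $c$, with $\sigma=1-1/c$ & $t=2$ & $t=3$ & $t=4$ & $t=10$\\ \hline
\cite{PTW10,ALRW17} & $\max\{\frac1{t\sigma^2},\frac{2t}{2t-1+\sigma^2}\}$ & $2$ & $4/3$ & $32/29$ & $80/77$\\ \hline
Corollary~\ref{cor:hamming} & $1+\frac{1-\sigma^2}{t\sigma^2}$ & $5/2$ & $2$ & $7/4$ & $13/10$
\end{tabular}
\caption{Exponent of $n$ in the space lower bound for $w=\Theta(\log n)$. The numerical columns have $c=2$.}
\label{tab}
\end{table}

Let $U=V=\{0,1\}^d$. To sample from $e_\sigma$, pick $x$ uniformly and obtain $y$ by flipping each coordinate independently with probability $(1-\sigma)/2$.

\subsection{GNS to Approximate Near Neighbor Search}

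The decision problem asks whether some data point is within distance $r$ of the query, or all are farther than $cr$. We use the reduction of~\cite{PTW10}. Put
\[
\lambda=\sqrt{d\ln n},\qquad r=\frac{d/2-\lambda}{c},\qquad \sigma=1-\frac1c+\frac{2\lambda}{d}\Big(1+\frac1c\Big),
\]
so that $r=(1-\sigma)d/2+\lambda$. Under the hypotheses of Corollary~\ref{cor:hamming}, $\sigma=(1+o(1))(1-1/c)$.

Given a random instance for $e_\sigma$, store the points $x_i$ with $b_i=1$. By Hoeffding's inequality, except with probability $1/n$, the query is within distance $r$ of $x_{i^*}$ and farther than $cr$ from every other $x_i$. In that case the correct decision is $b_{i^*}$. So success probability $2/3$ gives advantage $1/7$ for large $n$.

\subsection{Computing Expansion}

As in~\cite{PTW10,ALRW17}, the estimate comes from hypercontractivity.

\begin{lemma}\label{lem:cube}
Let $\beta,\gamma,\sigma\in(0,1)$ and $\theta=\sqrt{\ln\gamma/\ln\beta}$. If $3\theta\le1-\sigma^2$, then for $e_\sigma$ we have
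$\Psi(\beta,\gamma)\ge(1/\beta)^{(1-3\theta)/\sigma^2-1}$.
\end{lemma}
\begin{proof}
The two-function hypercontractivity theorem~\cite{OD14} states that $\Ex_{(x,y)\sim e_\sigma}f(x)g(y)\le\|f\|_{1+a}\|g\|_{1+a'}$ whenever $a,a'>0$ and $aa'=\sigma^2$. Let $B$ $\gamma$-capture $A$, with $\mu(B)\le\beta$. Put $u=-\ln\mu(B)$ and $v=-\ln\nu(A)$, so that $\ln(1/\gamma)\le\theta^2u$. Taking $f=\one_B$, $g=\one_A$, $a=1/\theta$ and $a'=\theta\sigma^2$ gives
\[
v+\theta^2u\ge\frac{\theta u}{1+\theta}+\frac{v}{1+\theta\sigma^2}.
\]
Hence $\sigma^2v\ge(1+\theta\sigma^2)\big(\frac1{1+\theta}-\theta\big)u\ge(1-3\theta)u$. Since $\ln(\mu(B)/\nu(A))=v-u$ and $u\ge\ln(1/\beta)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hamming}]
Apply Theorem~\ref{thm:main} with $\eps=1/7$. Then $\beta=n^{-1+o(1)}$ and $\gamma=n^{-o(1)}$, so $\theta=o(1)$. As $\sigma$ is bounded away from $1$, Lemma~\ref{lem:cube} gives
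\[
\log\Psi(\beta,\gamma)\ge(1-o(1))(\sigma^{-2}-1)\log n=(1-o(1))\frac{2c-1}{(c-1)^2}\log n.
\]
Now take $t$th roots.
\end{proof}

\section{A Matching Upper Bound}

\subsection{Preliminaries}\label{sec:curves}

Let $q,h\ge2$ be powers of two, let $k\ge1$ and $\ell\ge2k+3$, and put $\Delta=\ell hk$. Let $\Gamma\in\F_q[Y]$ be irreducible of degree $\ell$. We identify the field $W=\F_q[Y]/(\Gamma)$ with the polynomials of degree below $\ell$. Given nonzero $\lambda_0,\dots,\lambda_{k-1}\in W$, define for $f\in W$
\[
f_i=\lambda_if^{h^i}\in W,\qquad z_s(f)=(f_0(s),\dots,f_{k-1}(s)),\qquad C_f=\{(s,z_s(f)):s\in\F_q\}\subseteq\F_q^{k+1}.
\]
Apart from the multipliers $\lambda_i$, the $C_f$ are the curves of Parvaresh and Vardy~\cite{PV05}. If $q$ and $h$ are both powers of $p$, then $z_s$ is $\F_p$-linear; this linear variant appears in~\cite{Che10}. We fix the multipliers by the next lemma.

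\begin{lemma}\label{lem:pairwise}
The $\lambda_i$ can be chosen so that, for all $s\ne s'$ and uniform $f\in W$, the pair $(z_s(f),z_{s'}(f))$ is uniform in $\F_q^{2k}$.
\end{lemma}
\begin{proof}
The map $f\mapsto(z_s(f),z_{s'}(f))$ is $\F_2$-linear. If it is not onto, there are $\F_2$-linear functionals $\chi_i$ on $\F_q^2$, not all zero, with $\sum_i\chi_i(f_i(s),f_i(s'))=0$ for all $f$.

Fix $s,s'$ and the functionals, say with $\chi_j\neq0$, and fix all multipliers except $\lambda_j$. At most one value of $\lambda_j$ satisfies the identity. Indeed, if $\lambda\ne0$ were the difference of two such values, then $g=\lambda f^{h^j}$ would satisfy $\chi_j(g(s),g(s'))=0$ for all $f$. But $g$ ranges over all of $W$, so $(g(s),g(s'))$ ranges over $\F_q^2$. By a union bound, random nonzero multipliers fail with probability at most $q^{2k+2}/(q^\ell-1)<1$.
\end{proof}

For $J\le h^k$, let $\cP(N,J)$ be the $NJ$-dimensional $\F_q$-space of polynomials
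\[
P=\sum_{0\le j<J}P_j(Y)\prod_{i<k}X_i^{j_i},\qquad\deg P_j<N,
\]
where $j=\sum_ij_ih^i$ is the base-$h$ expansion. The restriction $P|_f=P(Y,f_0(Y),\dots,f_{k-1}(Y))\in\F_q[Y]$ has degree below $N+\Delta$. The following argument is from~\cite{PV05,GUV09}.

\begin{lemma}\label{lem:roots}
(a) If $P\in\cP(N,J)$ is nonzero, then $P|_f=0$ for fewer than $J$ elements $f\in W$.

(b) If $B\subseteq\F_q^{k+1}$ and $|B|<\Delta h^k$, then $|C_f\cap B|\ge2\Delta$ for fewer than $h^k$ elements $f\in W$.
\end{lemma}
\begin{proof}
(a) After dividing by a power of $\Gamma$, we may assume that some $P_j$ is nonzero modulo $\Gamma$. Reducing $P|_f=0$ modulo $\Gamma$ gives $\sum_{j<J}P_j\big(\prod_i\lambda_i^{j_i}\big)f^j=0$ in $W$. So $f$ is a root of a fixed nonzero polynomial of degree below $J$.

(b) Some nonzero $P\in\cP(\Delta,h^k)$ vanishes on $B$. If $|C_f\cap B|\ge2\Delta$, then $P|_f$ has more roots than its degree and is zero. Apply (a).
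\end{proof}

We also use the decoding step of~\cite{WY05} and of multiplicity codes~\cite{KSY14}. The \emph{Hasse derivatives} of $P$ at $z$ are the coefficients of $P(z+X)$ as a polynomial in the vector of variables $X$. The order of a derivative is the total degree of its monomial.

\begin{lemma}\label{lem:hermite}
Let $P$ be a polynomial of total degree at most $D$ over a field, and let $g$ be a vector of univariate polynomials of degree below $a$. Let $\tau_1,\dots,\tau_t$ be distinct field elements, and suppose $tr>(a-1)D$. Then $g$ and the Hasse derivatives of $P$ of order below $r$ at $g(\tau_1),\dots,g(\tau_t)$ determine $P\circ g$.
\end{lemma}
\begin{proof}
They determine $P(g(T))$ modulo $(T-\tau_j)^r$ for every $j$, and $P(g(T))$ has degree below $tr$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tight}}

\noindent{\em Parameters:} Let $p$ be the least power of two with $p\ge4t/\gamma$, and let $L$ be the least power of $p$ with $L\ge\log^5n$. Set
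\[
a=\lceil(1-\alpha)t\rceil,\quad u=\lceil16\alpha^{-2}\ln p\rceil,\quad q=L^u,\quad h=q/L,\quad k=6u,\quad K=q^k,
\]
\[
\ell=\Big\lceil\frac{\rho\log n}{a\log q}\Big\rceil+4k,\qquad w=Kq^{-10},\qquad M=\lceil nq/K\rceil.
\]
Then $h^k=Kq^{-6}$ and $\sqrt K\le w\le K\le(\log n)^{O(\log^2(t/\gamma))}$. In particular $K\le n$ for large $n$, so $M\le2nq/K\le n$. Also $\ell k=O(\log n\log\log n)$ and $\gamma L\ge\log^3n$, so $2\Delta\le\gamma q/4$.

\medskip\noindent{\em The Graph:} Let $V=[M]\times W^a$ and $U=[M]\times\F_p\times\F_q^{k+1}$. We view $g=(g_0,\dots,g_{a-1})\in W^a$ as the polynomial $g(\tau)=\sum_jg_j\tau^j$. The query $(i,g)$ is adjacent to the $pq$ points
\[
\big(i,\tau,s,z_s(g(\tau))\big),\qquad \tau\in\F_p,\ s\in\F_q.
\]
The graph is biregular by Lemma~\ref{lem:pairwise}. Its edge density is $1/(MK)\le1/(qn)$, so it is $\frac1q$-weakly independent.

\medskip\noindent{\em Expansion:} Let $\mu(B)\le w\log^3n/n$. As $|U|\le2npq^2$, we have $|B|\le q^3w<h^k$. Call a query \emph{dense} if at least a $\gamma/2$ fraction of its neighbors lie in $B$.

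If $(i,g)$ is dense, then for at least $\gamma p/4\ge a$ values of $\tau$, the curve $C_{g(\tau)}$ has at least $\gamma q/4\ge2\Delta$ points in the slice of $B$ indexed by $(i,\tau)$. For such a $\tau$, Lemma~\ref{lem:roots}(b) leaves fewer than $h^k$ possibilities for $g(\tau)$. Any $a$ values determine $g$, and there are at most $|B|$ possibilities for $i$. So there are at most $|B|(ph^k)^a\le|B|K^a$ dense queries.

If $B$ $\gamma$-captures $A$, then at least $\gamma|A|/2$ queries in $A$ are dense. Since $2pq/\gamma\le K$,
\[
\frac{\mu(B)}{\nu(A)}=\frac{|B|}{|A|}\cdot\frac{q^{\ell a}}{pqK}\ge\frac{\gamma}{2K^a}\cdot\frac{n^\rho K^{4a}}{pqK}\ge n^\rho.
\]

\medskip\noindent{\em The Tables:} Identify $\F_q^k$ with $\F_p^\kappa$ linearly, where $\kappa=uk\log_pL$. Let $F_{i,\tau,s}(z)$ be $1$ if $(i,\tau,s,z)$ is a data point with bit $1$, and $0$ otherwise. Write it as a polynomial over $\F_p$ with exponent vectors in $\Omega=\{0,\dots,p-1\}^\kappa$. Let $D_0=\kappa(p-1)/2$ and $D=(1+\alpha/2)D_0$. Split $F_{i,\tau,s}$ into its \emph{low part}, of total degree at most $D$, and the remaining \emph{high part}. Let $r=\lfloor(1-\alpha)D\rfloor+1$, so that $r-1\le(1-\alpha/2)D_0$.

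All $t$ tables are equal, and have one cell for each $(i,f)\in[M]\times W$. For every $(\tau,s)$, this cell stores
\begin{itemize}
\item the coefficients of the high part of $F_{i,\tau,s}$, and
\item the Hasse derivatives of order below $r$ of the low part, at the point $z_s(f)$.
\end{itemize}
Derivatives indexed outside $\Omega$ vanish and are omitted. Thus each of the two lists is indexed by vectors of $\Omega$ whose coordinate sum deviates from its mean $D_0$ by at least $\alpha D_0/2$, in a fixed direction. By Hoeffding's inequality each list has length at most $K\exp(-\alpha^2\kappa/8)\le KL^{-2k}=Kq^{-12}$. A cell therefore needs at most $2pq\,Kq^{-12}\log p\le w$ bits. The total space is
\[
tmw=tMq^\ell w\le t\cdot n\cdot n^{\rho/a}qK^4\cdot K\le w^{12}n^{1+\rho/a}.
\]

\medskip\noindent{\em The Query Algorithm:} Fix distinct $\tau_1,\dots,\tau_t\in\F_p$. The query $(i,g)$ reads the cells $(i,g(\tau_j))$. For $s\in\F_q$ let $G_s(T)=\sum_{j<a}z_s(g_j)T^j$. By linearity, $G_s(\tau)=z_s(g(\tau))$ for all $\tau\in\F_p$.

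We have $tr>(1-\alpha)tD\ge(a-1)D$. So for every $(\tau,s)$, Lemma~\ref{lem:hermite} recovers the low part of $F_{i,\tau,s}$ along $G_s$. The high part is stored explicitly. Hence the query learns $F_{i,\tau,s}(G_s(\tau))$ for all $(\tau,s)$, that is, it learns which of its neighbors are data points with bit $1$. It outputs $1$ if there is such a neighbor, and $0$ otherwise. \qed

\section{A Counterexample to the Static Conjecture}\label{sec:static}

We prove Theorem~\ref{thm:static}, using the curves of Section~\ref{sec:curves} with new parameters. Let $h$ be the least power of two with $h^k\ge n$, and let $\ell=2k+3$ and $\Delta=\ell hk$. Let $p$ be the least power of two with $p\ge5k\Delta$, and put $q=p^k$. Then
\[
h<2n^{1/k},\qquad p=O(k^3h),\qquad q\ge n,\qquad\log q=O(\log n).
\]
Take $U=W$ and $V=\F_q^{k+1}$, and join $x$ to the $q$ points of $C_x$. By Lemma~\ref{lem:pairwise} the graph is biregular. Its edge density is $q^{-k}\le n^{-2}$, so it is $\frac1n$-weakly independent.

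\subsection{Computing Expansion}

\begin{lemma}\label{lem:expand}
$\Phi_r(\delta,\gamma)\ge\gamma^2/(\delta+1/q)$. In particular, $\Phi_r(\frac1n,\gamma)\ge\gamma^2n/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pairwise}, for uniform $x$ the quantity $\nu_x(A)$ is an average of $q$ pairwise independent indicators. Its mean is $\nu(A)$, so $\Ex\nu_x(A)^2\le\nu(A)^2+\nu(A)/q$. If $B$ $\gamma$-captures $A$, the Cauchy--Schwarz inequality gives
\[
\gamma^2\nu(A)^2\le e(B,A)^2\le\mu(B)\,\nu(A)\,(\nu(A)+1/q).\qedhere
\]
\end{proof}

\subsection{The Data Structure}

\begin{lemma}\label{lem:structure}
A set $S\subseteq U$ of at most $n$ points, with their bits, can be stored in $|S|\,n^{2/k}k^{O(k)}\log n$ words of $O(\log n)$ bits, so that $O(p\log n)$ probes find a neighbor in $S$ of any query that has one.
\end{lemma}

The proof combines rational interpolation in the style of Berlekamp and Welch with a cascade like that of Bloomier filters~\cite{CKRT04}. The evaluation step is the subfield method of Bhargava, Ghosh, Kumar and Mohapatra~\cite{BGKM22}.

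\begin{proof}
Store the points and their bits in a sorted array, and encode the position of $x$ as a label $\lab(x)\in\F_q$.

\medskip\noindent{\em Interpolation.} Let $S_0=S$. Given a nonempty $S_j$, put $J=\lceil2|S_j|/3\rceil\le h^k$. Choose $P^{(j)},Q^{(j)}\in\cP(4\Delta,J)$, not both zero, with
\[
Q^{(j)}|_x=\lab(x)\cdot P^{(j)}|_x\qquad\text{for all }x\in S_j.
\]
This is possible because there are at most $5\Delta|S_j|$ homogeneous linear equations in $8\Delta J>5\Delta|S_j|$ unknowns. If $P^{(j)}$ were zero, the nonzero polynomial $Q^{(j)}$ would restrict to zero for $|S_j|\ge J$ elements, contrary to Lemma~\ref{lem:roots}(a). So $P^{(j)}\ne0$, and by the same lemma
\[
S_{j+1}=\{x\in S_j:P^{(j)}|_x=0\}
\]
has at most $J-1<2|S_j|/3$ elements. The process ends after $O(\log n)$ rounds.

\medskip\noindent{\em Exceptions.} The \emph{guess} for a query $y$ is $Q^{(j)}(y)/P^{(j)}(y)$, for the least $j$ with $P^{(j)}(y)\ne0$, if there is one. Let $x\in S_j\setminus S_{j+1}$. The polynomials $P^{(0)},\dots,P^{(j-1)}$ vanish on all of $C_x$, while $P^{(j)}$ vanishes at fewer than $5\Delta$ points of $C_x$. At every other point of $C_x$ the guess is $\lab(x)$.

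We keep the exceptional pairs $(y,x)$, where $y\in C_x$ and $P^{(j)}(y)=0$, in a balanced search tree ordered first by $y$. The tree takes $O(k\Delta|S|)$ words. A query checks whether its guess is the label of one of its neighbors, and also searches for itself in the tree. If it has a neighbor in $S$, one of the two steps finds a neighbor. Apart from computing the guess, this takes $O(k\log n)$ probes.

\medskip\noindent{\em Evaluation.} Let $k'\le k$ be the least integer with $h^{k'}\ge|S|$. Each of our $O(\log n)$ polynomials involves only $Y,X_0,\dots,X_{k'-1}$, and has total degree below $5\Delta$. We store its values on the subfield grid $\F_p^{k'+1}$. The number of these values is
\[
p^{k'+1}\le p\,(p/h)^k\,h|S|\le|S|\,n^{2/k}k^{O(k)}.
\]
Write $\F_q=\F_p(\theta)$. Any point of $\F_q^{k'+1}$ equals $g(\theta)$ for a vector $g$ of polynomials over $\F_p$ of degree below $k$. The $p$ points $g(\tau)$ with $\tau\in\F_p$ lie in the grid, and $p>5\Delta(k-1)$. By Lemma~\ref{lem:hermite} with $r=1$, the values stored there determine the value at $g(\theta)$. So the guess is computed with $O(p\log n)$ probes.
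\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
The expansion bound is Lemma~\ref{lem:expand}. Apply Lemma~\ref{lem:structure} to the set of data points, and pad the memory to at least $n$ cells. A repeated point is never a unique neighbor, so one copy of it suffices. The query time is $O(p\log n)=O(n^{1/k}\log^4n)$.
\end{proof}

\section{Dynamic Data Structures}

\subsection{Amortized Updates}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}(a)]
Take the graph of Section~\ref{sec:static} with $k=\lceil\sqrt{\log n/\log\log n}\,\rceil$, so that Lemma~\ref{lem:structure} uses $|S|n^{o(1)}$ words. In the cell probe model, the cost of building this structure is that of reading $S$ and writing those words.

We apply the logarithmic method of Bentley and Saxe~\cite{BS80}. After every $n$ updates, all present points are rebuilt into one structure. The insertions since then are grouped into blocks whose sizes are distinct powers of two, with one structure per block. Two blocks of equal size are merged by rebuilding from their undeleted points. An insertion takes part in $O(\log n)$ merges, so the amortized cost is $n^{o(1)}$.

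With each array entry we keep the list of its fewer than $5\Delta$ exceptional pairs. To delete a point, we find its entry by binary search in each structure, mark it, and remove its pairs from the tree. This costs $n^{o(1)}$. A query runs on all $O(\log n)$ structures and ignores marked entries. A present neighbor is either named by the guess in its structure or still has its pair in the tree, so the answer is correct.
\end{proof}

\subsection{Worst-Case Updates}

To spread a rebuild over many updates, as in Overmars and van Leeuwen~\cite{OvL81}, we need near-linear construction time. We do not know how to achieve this for the interpolation in Lemma~\ref{lem:structure}, so we use a simpler graph and longer words.

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}(b)]
Let $q=2^{\lceil\sqrt{\log n}\rceil}$, and let $d$ be least with $q^d\ge nq^2$. Take $U=\F_q^d$, let $V$ be the set of affine lines, and join each line to its points. The edge density is $q^{1-d}\le1/(qn)$.

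\medskip\noindent{\em Expansion.} Let $\gamma\ge2/q$, let $B$ $\gamma$-capture $A$, and let $N=|B\cap y|$ for a uniform line $y$. Two distinct random points of $y$ form a uniform pair of distinct points of $U$. The average of $N$ over $A$ is at least $\gamma q\ge2$. By convexity,
\[
q^2\mu(B)^2\ge\Ex N(N-1)\ge\nu(A)\gamma^2q^2/2.
\]
Hence $\Phi_r(\frac1n,\gamma)\ge\gamma\sqrt{n/2}$. It remains to give a data structure with $t\le q/4$ and $w,t_U\le n^{o(1)}$.

\medskip\noindent{\em Line tables.} Let $1\le d'=O(\sqrt{\log n})$ and $r=d'\lceil\log^2n\rceil$. A function $F:\F_q^{d'}\to\F_q$ is a polynomial with individual degrees below $q$. Its \emph{line table} has one cell for each point, holding the Hasse derivatives at that point with index in $\{0,\dots,r-1\}^{d'}$. A cell has $r^{d'}\log q=n^{o(1)}$ bits. By Lemma~\ref{lem:hermite} with $a=2$, reading $\lceil q/\log^2n\rceil$ cells recovers $F$ on any parametrized line, possibly a constant one.

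The table is obtained from the values of $F$ by applying a fixed $qr\times q$ matrix along each coordinate in turn. This takes $q^{d'}n^{o(1)}$ time on a RAM. Functions with $O(\log n)$-bit values are handled componentwise, in the same cells.

\medskip\noindent{\em Records.} A \emph{record} consists of a time, a point and its status, which is $0$, $1$ or absent. Each update emits a record for its point. We also keep the present points in a queue, indexed by a search tree. After each update the front point, if there is one, moves to the back and emits a fresh record. Thus each time step emits at most two records, and every present point has a record of age below $n$. The status of a point is given by its latest record of age below $n$, and it is absent if there is none. We keep the records of the last $2n$ steps in a cyclic log.

\medskip\noindent{\em Updates.} For $0\le i\le\log n$, let $d_i$ be least with $q^{d_i}\ge2^{i+1}q^2$, and fix a uniformly random linear map $H_i:\F_q^d\to\F_q^{d_i}$. At level $i$, cut time into blocks of $2^i$ steps. For each block, let $F(z)$ be its latest record whose point $x$ has $H_i(x)=z$, or a blank if there is none. Times are stored relative to the block.

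Building the line table of $F$ takes time $2^in^{o(1)}$, and we spread this work over the next block. At each level we retain the tables of the four blocks before the current one. The worst-case update time is $n^{o(1)}$.

\medskip\noindent{\em Queries.} A query $y$ reads the records of the last two steps from the log. From each finished table at each level $i$, it recovers $F$ on $H_i(y)$. This takes $t=O(q/\log n)\le q/4$ probes. It assigns to each $x\in y$ the status given by the latest record of age below $n$ that it has seen for $x$, and answers accordingly.

All records seen are genuine, so the query can err only by missing the latest record of some $x\in y$. Suppose this record has age in $[2^{i+1},2^{i+2})$ and below $n$. Then the table of its level-$i$ block is finished and still retained. The record is missed only if another point of that block collides with $x$ under $H_i$. For any fixed sequence of operations this has probability at most $2^{i+1}q^{-d_i}\le q^{-2}$. A union bound over the $q$ points of $y$ bounds the error by $1/q$.
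\end{proof}

\end{document}
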